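\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PoM}{\mathcal P^1\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\bfl}{\boldsymbol\ell}
\newcommand{\bfh}{\mathbf h}
\newcommand{\bfb}{\boldsymbol\beta}
\newcommand{\Av}{\mathsf A}
\newcommand{\Bx}{\mathsf B}
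\newcommand{\ex}{\mathsf e}
\newcommand{\Mirz}{\mathrm{Mirz}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\dAGY}{d_{\mathrm{AGY}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title[Uniform equidistribution of twist tori]{Uniform equidistribution of twist tori, with cusps and boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that twist tori in moduli spaces of hyperbolic surfaces, closed or with cusps or geodesic boundary, equidistribute with a power saving that is uniform in the lengths and weights of the pants curves. We determine exactly which sequences of twist tori converge to the Mirzakhani measure. With cusps, the analogue of Mirzakhani's twist torus conjecture turns out to be false in general: the once-punctured torus aside, it holds if and only if no pair of pants has exactly one cusp.
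\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $S$ be an oriented surface of genus $g$ with $n\ge0$ labeled holes, and put $N=3g-3+n$. We assume that $N\ge1$ and $(g,n)\ne(1,1)$. Fix $\bfb\in\RR_{\ge0}^n$. Let $\T$ and $\M$ be the Teichm\"uller and moduli spaces of hyperbolic structures on $S$ in which the $j$th hole is a geodesic boundary of length $\beta_j$, or a cusp if $\beta_j=0$.

Given a pants decomposition $\gamma=\gamma_1\cup\dots\cup\gamma_N$ and $\bfl\in\RR_{>0}^N$, prescribing the length of each $\gamma_j$ to be $\ell_j$ and letting the twists vary produces a \textbf{twist torus} in $\M$. Write $\tau_\gamma(\bfl)$ for its Lebesgue probability measure. Let $B(X)$ be the Thurston measure of the set of measured laminations of length at most $1$ on $X$, and let $b_S$ be the integral of $B$ against the Weil--Petersson volume.

\begin{question}\label{q:main}
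Suppose $\bfb=0$. Does $\tau_\gamma(L,\dots,L)$ converge to $\frac{B(X)}{b_S}\,d\vol_{\WP}(X)$ as $L\to\infty$?
\end{question}

For closed surfaces, a positive answer is Mirzakhani's twist torus conjecture \cite[Problem 13.2]{Wright}. The question with cusps was posed by Arana-Herrera \cite[\S1]{AH}.

The problem lifts to the bundle $p:\PoM\to\M$ of unit length measured laminations, always taken to be compactly supported in the interior. Integrating the coned-off Thurston measures of the fibers against $\vol_{\WP}$ gives the \textbf{Mirzakhani measure} $\mu_{\Mirz}$, so that $p_*\mu_{\Mirz}=B\,d\vol_{\WP}$. For weights $\bfh\in\RR^N_{>0}$ with $\bfl\cdot\bfh=1$, recording the lamination $\bfh\gamma$ lifts $\tau_\gamma(\bfl)$ to an earthquake flow invariant probability measure $\mu_\gamma(\bfl,\bfh)$ on $\PoM$.

Calderon and Farre \cite[Theorem 1.2]{CF} proved that, when $S$ is closed and $\bfl,\bfh$ are fixed, the measures $\mu_\gamma(e^t\bfl,e^{-t}\bfh)$ converge as $t\to\infty$ outside a set of zero density. They also discovered that the limit depends on $\bfl$. We prove an estimate for each individual torus, on surfaces with or without holes.

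Let $P$ be a component of $S\setminus\gamma$. List its boundary lengths as $a\le b\le c$, \emph{counting each hole of $S$ as $0$}, and define its \textbf{excess} to be $\ex(P)=|a+b-c|/2$. Extending the notation of \cite{CF}, let $\nabla_\gamma(\bfl)$ be the number of pairs of pants of excess zero. The \textbf{width} of the torus is
\[w_\gamma(\bfl)=\min\big(\{\ell_1,\dots,\ell_N\}\cup\{\ex(P):\ex(P)\neq0\}\big).\]
In \S\ref{subsec:ribbon} we attach to $(\gamma,\bfl)$ a component $\cQ$ of a stratum of quadratic differentials. It is unchanged by scaling $\bfl$, and it is the principal stratum exactly when $\nabla_\gamma(\bfl)=0$. Lipschitz functions on $\PoM$ are defined by the smooth structure of $\T$ and the piecewise linear structure of $\ML$.

\begin{theorem}\label{mainthm}
There are $\kappa=\kappa(g,n)>0$ and earthquake flow invariant probability measures $\mu_\cQ$ on $\PoM$, one for each of the components $\cQ$ above, with the following property. For every compactly supported Lipschitz function $f$ there is a constant $C_f$ such that, for all $\gamma$, $\bfl$ and $\bfh$,
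\[\left|\int f\,d\mu_\gamma(\bfl,\bfh)-\int f\,d\mu_\cQ\right|\le C_f\,w_\gamma(\bfl)^{-\kappa}.\]
Moreover,
\begin{enumerate}
\item if $\nabla_\gamma(\bfl)=0$, then $\mu_\cQ=\mu_{\Mirz}/b_S$;
\item if $\nabla_\gamma(\bfl)>0$, then $\mu_\cQ$ and $\mu_{\Mirz}$ are mutually singular.
\end{enumerate}
\end{theorem}

Along a ray $(e^t\bfl,e^{-t}\bfh)$ the error is $O(e^{-\kappa t})$ for all $t$. In particular, for closed surfaces $\mu_\cQ$ is the limit found in \cite{CF}. The theorem also allows the lengths to grow at unrelated rates, and the condition it imposes on them cannot be weakened.

\begin{theorem}\label{thm:criterion}
A sequence of measures $\mu_\gamma(\bfl,\bfh)$ converges to $\mu_{\Mirz}/b_S$ if and only if all the lengths $\ell_j$ and all the excesses $\ex(P)$ tend to infinity. If one of these quantities stays bounded, then every weak-$*$ limit is singular to $\mu_{\Mirz}$.
\end{theorem}

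Mutually singular measures on $\PoM$ could have the same image in $\M$. We show that this does not happen for the measures of Theorem \ref{mainthm}, which settles Question \ref{q:main}.

\begin{theorem}\label{thm:cusps}
Suppose $\bfb=0$, allowing $n=0$. If $\nabla_\gamma(\bfl)>0$, then $p_*\mu_\cQ\ne p_*\mu_{\Mirz}/b_S$. Consequently, the answer to Question \ref{q:main} is positive if and only if no component of $S\setminus\gamma$ has exactly one cusp. For odd $n$ it is negative for every $\gamma$.
\end{theorem}

As in \cite{CF}, we first treat tori of flat surfaces and then return to hyperbolic ones, but both steps need new arguments. The tangent space $V$ of a flat twist torus is Lagrangian in cohomology, and we show that the Kontsevich--Zorich cocycle contracts the quotient by $V$. It follows that if the real parts of the periods concentrate near a set of codimension $\sigma$, then at an earlier time they concentrated near a set of codimension about $(1+\zeta)\sigma$, for a fixed $\zeta>0$. Codimension is bounded, so there is no concentration, and the spectral gap gives equidistribution. To return to $\PoM$, we write hyperbolic holonomy as a product of nonnegative matrices read off from the flat surface. This replaces the conjugacy of \cite{MirzEQ,CFcont}, which is what confines \cite{CF} to closed surfaces.

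\begin{remark}
The exponent $\kappa$ is not explicit. When some excess is nonzero but bounded along a sequence, Theorem \ref{thm:criterion} shows that the limits are singular, but we do not identify them.
\end{remark}

\subsection{Context: expanding translates in strata}
The exceptional times in \cite{CF} come from combining the averaged equidistribution of Eskin--Mirzakhani--Mohammadi \cite{EMM} with a theorem of Forni \cite{Forni}, who conjectured that they are unnecessary. Chaika and Khalil \cite{CK} obtained density and full support statements, valid along all times, for certain tori through Veech surfaces. Solan \cite{Solan} has announced a proof of Forni's conjecture. Together with \cite{CF}, this would give convergence along each fixed ray for closed surfaces, without a rate. We claim no priority for that case, and we do not use the announcement.

Improving a dimension and then applying a spectral gap is a scheme familiar from homogeneous dynamics \cite{LMW,BH}. The count in \eqref{eqn:twopoint} is the two-slice argument from the Kakeya problem; compare \cite{Bourgain}. Our gain comes from the difference between the rates $1+\zeta$ and $1-\zeta$, and a comparison of the same kind ends the argument sketched in \cite{Solan}. Potential theory for the Hodge norm on Teichm\"uller discs goes back to Kontsevich and Forni \cite{Fornidev}. Our matrix products are modeled on the shear coordinates of Thurston and Bonahon \cite{Thurston,Bonahon}.

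\section{Flows and norms on strata}\label{sec:background}

\subsection{Period coordinates}
Let $\cQ$ be a component of a stratum of quadratic differentials with at most simple poles, possibly with marked regular points. Let $\Sigma$ be the set of zeros, poles and marked points, and let $(\widehat S,\widehat\Sigma)$ be the holonomy double cover. Put
\[H=H^1(\widehat S,\widehat\Sigma;\RR)^-,\qquad \overline H=H^1(\widehat S;\RR)^-,\qquad d=\dim H.\]
A bar denotes the projection $H\to\overline H$. The space $\overline H$ carries the symplectic intersection form $\langle\cdot,\cdot\rangle$ and the Hodge norm. We identify cohomology groups by parallel transport, working with marked surfaces when necessary. In period coordinates $q=x+iy$ with $x,y\in H$, and the geodesic and horocycle flows are
\[g_tq=e^tx+ie^{-t}y,\qquad u_sq=(x+sy)+iy.\]
Let $\vol$ be Lebesgue measure on $\cQ$ and $\nu_\cQ$ the Masur--Smillie--Veech probability measure on the unit area locus $\cQ^1$. The surfaces of area at most $A$ in the cone over $\Omega\subset\cQ^1$ have volume proportional to $A^d\nu_\cQ(\Omega)$.

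The letters $C$ and $c$ denote positive constants that may change from line to line. Until Section \ref{sec:hyp} they depend only on $\cQ$. We fix $r=10^{-3}$.

\subsection{The AGY norm}
For $v\in H\otimes\CC$, set $\|v\|_q=\sup_I|v(I)|/|I|$, where $I$ runs over the saddle connections of $q$. Let $\sys(q)$ be the length of the shortest saddle connection. From the definition and the density of saddle connection directions,
\begin{equation}\label{eqn:growth}
\|y\|_q=1,\qquad \|v\|_{g_tq}\le e^{|t|}\|v\|_q\quad(v\in H).
\end{equation}
This Finsler metric is complete, and along a path of length $l$ the norm and the systole change by a factor of at most $e^l$; see \cite[\S2.2.2]{AGY} and \cite[Proposition 5.5]{AG}. Integrating along straight lines gives a fact that we use constantly: \emph{the ball $\{q+v:\|v\|_q\le1/2\}$ is a period chart of the marked stratum, on which the norm and the systole are within a factor $2$ of their values at $q$.} Scaling is an isometry, and we write $\dAGY$ for the quotient metric on $\cQ^1=\cQ/\RR_{>0}$.

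\begin{lemma}\label{lem:thick}
Let $q\in\cQ^1$ have systole at least $\epsilon$, where $\epsilon\le1/2$.
\begin{enumerate}
\item The Delaunay edges of $q$ have length at most $\epsilon^{-C}$. If $\|v\|_q\le\epsilon^C$, the map $q\to q+v$ that is affine on Delaunay triangles has derivative within $\epsilon^{-C}\|v\|_q$ of the identity.
\item The ball $\|v\|_q\le1/2$ has volume between $\epsilon^C$ and $\epsilon^{-C}$, consists of surfaces of area at most $\epsilon^{-C}$, and maps at most $\epsilon^{-C}$-to-one to $\cQ$.
\item On $\overline H$, the Hodge norm and the quotient of $\|\cdot\|_q$ agree up to a factor $\epsilon^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Delaunay triangle has sides at least $\epsilon$ and circumradius at most the diameter of $q$, which is $O(1/\epsilon)$. Its area is therefore at least $c\epsilon^4$. So $v$ is represented by a closed form, constant on each triangle, of size at most $\epsilon^{-C}\max|v(I)|$, where $I$ runs over the edges. This proves (1). It also shows that $\|\cdot\|_q$ is within a factor $\epsilon^{-C}$ of the sup norm in a basis of the integer lattice, which gives the volume and area bounds. A mapping class taking one point of the ball to another acts on $H$ by an integer matrix of $\|\cdot\|_q$-norm at most $4$. There are at most $\epsilon^{-C}$ such matrices, proving (2).

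The piecewise constant form bounds the Hodge norm from above. Conversely, let $\operatorname{Re}\phi$ be a harmonic representative, with $\phi$ holomorphic. Cauchy's estimate on flat discs and cones of radius comparable to $\epsilon$ gives $|\int_I\phi|\le C\epsilon^{-1}|I|\,\|\phi\|_{L^2}$ for every saddle connection $I$.
\end{proof}

\subsection{Rigidity, mixing and non-divergence}
We use the following results. The first three are applied to double covers, with marked points handled as usual by a further cover branched over them.

\begin{theorem}\label{thm:inputs}
\leavevmode
\begin{enumerate}
\item \cite{EM,EMM,AEM} There are countably many $\SL_2\RR$ orbit closures in $\cQ^1$. The cone over each is locally a finite union of subspaces $W\otimes\CC$, where $W\subset H$ and $\overline W$ is symplectic.
\item \cite[Theorem 2.10]{EMM} If $q$ has dense $\SL_2\RR$ orbit and $J$ is an interval, then the uniform measures on $\{g_tu_sq:0\le t\le T,\ s\in J\}$ converge to $\nu_\cQ$ as $T\to\infty$.
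\item \cite{AG,Ratner} The action on $L^2(\nu_\cQ)$ has a spectral gap. Hence $|\int f\cdot (f\circ u_s)\,d\nu_\cQ|\le C(1+|s|)^{-c}$ for every $1$-Lipschitz $f$ of mean zero with $|f|\le2$.
\item \cite[Theorem 6.3]{MW} There are $\rho_0,c_0>0$ such that the following holds. Let $J$ be an interval, let $\rho\le\rho_0$, and suppose each saddle connection of $q\in\cQ^1$ has length at least $\rho$ on $u_sq$ for some $s\in J$. Then the proportion of $s\in J$ with $\sys(u_sq)<\epsilon$ is at most $C(\epsilon/\rho)^{c_0}$.
\end{enumerate}
\end{theorem}

Put $\hgt=\sys^{-c_0/2}$, a proper function on $\cQ^1$ that is bounded away from zero. Along the arc $g_tu_{[-r,r]}q$, every saddle connection reaches length $ce^t\sys(q)$. So item (4) gives
\begin{equation}\label{eqn:drift}
\int_{-r}^r\hgt(g_tu_sq)\,ds\le Ce^{-ct}\hgt(q)+C\qquad(t\ge0).
\end{equation}

\section{Flat twist tori}\label{sec:flat}

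Call a subspace $V\subset H$ \textbf{Lagrangian} if it is the full preimage of a Lagrangian subspace of $\overline H$. Let $q\in\cQ^1$ be horizontally periodic, and let $V$ be spanned by the classes $\gamma_j^*$ dual to its horizontal cylinders. Then $y\in V$, and twisting the cylinders sweeps out the \textbf{flat twist torus} $\TT$, the image of $q+V$ in $\cQ^1$. We call $\TT$ Lagrangian if $V$ is. Its \textbf{width} $w(\TT)$ is the length of the shortest horizontal saddle connection, and $\nu_\TT$ is its Lebesgue probability measure.

The torus $g_t\TT$ has width $e^tw(\TT)$ and measure $(g_t)_*\nu_\TT$. Since $\nu_\TT$ is horocycle invariant, Theorem \ref{thm:inputs}(4) applied to long intervals gives
\begin{equation}\label{eqn:tight}
\int\hgt\,d\nu_\TT\le C\quad\text{and}\quad\nu_\TT(\sys<\epsilon)\le C\epsilon^{c_0}\qquad\text{whenever }w(\TT)\ge1.
\end{equation}
In this section we assume that $\cQ$ contains a Lagrangian twist torus, and we prove the following.

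\begin{theorem}\label{thm:flat}
For every Lagrangian twist torus $\TT\subset\cQ^1$ and every $1$-Lipschitz $f:\cQ^1\to[-1,1]$,
\[\left|\int f\,d\nu_\TT-\int f\,d\nu_\cQ\right|\le Cw(\TT)^{-c}.\]
\end{theorem}

\subsection{Contraction transverse to the torus}
Let $V$ be Lagrangian. For $\xi\in H\setminus V$, let $|\xi|_q$ be the Hodge distance from $\overline\xi$ to $\overline V$. Choose a real symplectic basis in which $\overline V$ consists of the classes with vanishing $a$-periods, and let $\Pi(q)$ be the period matrix of the anti-invariant holomorphic forms. The bilinear relations give $|\xi|_q^2=\xi_a^{\mathsf T}(\operatorname{Im}\Pi(q))\xi_a$, where $\xi_a$ lists the $a$-periods of $\xi$. Thus \emph{$|\xi|_q^2$ is a positive pluriharmonic function of the marked surface $q$.} In particular,
\[h_\xi(s+ie^{-2t})=|\xi|^2_{g_tu_sq}\]
is a positive harmonic function on the upper half plane.

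Consider pairs $(q,V)$ with $q\in\cQ^1$, $V$ Lagrangian and $y\in V$. We suppress $V$ from the notation. For $t\ge0$, let $D_t(q)$ be the larger of the following two numbers:
\begin{itemize}
\item the norm of the identity map of $H/V$, from $|\cdot|_q$ to $|\cdot|_{g_tq}$;
\item $e^{-t}$ times the norm of the identity map of $H/\RR y$, from the quotient of $\|\cdot\|_q$ to that of $\|\cdot\|_{g_tq}$.
\end{itemize}
The second number is at most $1$. We have $D_t\le e^t$ and $D_{t+t'}(q)\le D_t(q)D_{t'}(g_tq)$. Also,
\begin{equation}\label{eqn:const}
C^{-1}\le D_t(q')/D_t(q)\le C\qquad\text{if }g_tq'=g_tq+v,\quad v\in V,\quad\|v\|_{g_tq}\le1/4.
\end{equation}
Indeed $\|q'-q\|_q\le1/4$ by \eqref{eqn:growth}, so the AGY norms are comparable at both times, and so are the norms $|\cdot|$ by Harnack's inequality. Finally, the Poisson representation of $h_\xi$ gives $\int_{-1}^1h_\xi(s+ie^{-2t})\,ds\le Ch_\xi(i)$. Summing over an orthonormal basis of $H/V$ yields
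\begin{equation}\label{eqn:L2}
\int_{-1}^1D_t(u_sq)^2\,ds\le C.
\end{equation}

\begin{lemma}\label{lem:pointwise}
For every pair $(q,V)$ and almost every $v\in V$ with $\|v\|_q\le1/4$, we have $D_t(q+v)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
If a subspace $W\otimes\CC$ from Theorem \ref{thm:inputs}(1) meets $q+V$ in positive measure, then $V\subset W$. A symplectic subspace containing a Lagrangian is the whole space, so $W=H$. Hence almost every $q+v$ has dense orbit. By Fubini's theorem, it suffices to show that $D_t(u_sq)\to0$ for almost every $s$ when $q$ has dense orbit.

Let $Z\subset\cQ^1$ consist of those $q'$ for which there are a Lagrangian $V'$ and a class $\xi\notin V'$ such that the Hodge distance from $\overline\xi$ to $\overline{V'}$ is constant along $\SL_2\RR\cdot q'$. This set is invariant, and it is closed because Grassmannians are compact. We claim that it contains no point $q'$ of a Lagrangian twist torus. Let $V''$ be the tangent space of that torus. Along $g_{-t}q'$ the moduli of the cylinders diverge, so the Hodge norm tends to $0$ on $\overline{V''}$. If $\xi\in V'+V''$, the distance in question tends to $0$. Otherwise $\overline\xi$ pairs nontrivially with a vector of $\overline{V'}\cap\overline{V''}$, and the distance tends to $\infty$. This proves the claim. By ergodicity and full support, $\nu_\cQ(Z)=0$.

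Apply Theorem \ref{thm:inputs}(2) to functions $0\le f\le1$ that are compactly supported off $Z$ and have integral close to $1$. It shows that for almost every $s$, the ray $g_tu_sq$ accumulates at a point $q'\notin Z$. By Fatou's theorem, $h_\xi$ has a finite nontangential limit at almost every $s$. Were this limit positive, we would have $|\xi|_{Mg_tu_sq}/|\xi|_{g_tu_sq}\to1$ for every $M\in\SL_2\RR$. Passing to a limit of $V$ and of the normalized Hodge-shortest representative of $\overline\xi$ modulo $\overline V$ would then give $q'\in Z$. So the limit is zero. Applying this to a basis of $H/V$ deals with the first number in the definition of $D_t$.

For almost every $s$, the vertical flow on each component of the double cover of $u_sq$ is uniquely ergodic and has no saddle connections \cite{KMS}. Write $u_sq=x+iy$. Every class in $H/\RR y$ has a representative $\xi$ with $\langle\overline\xi,\overline x\rangle=0$. Saddle connections $I$ whose directions tend to the vertical become long and equidistribute, so $\xi(I)/|I|\to0$ along them. Therefore
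\[e^{-t}\|\xi\|_{g_tu_sq}=\sup_I\frac{|\xi(I)|}{|e^{2t}x(I)+iy(I)|}\longrightarrow0.\qedhere\]
\end{proof}

Write $\dist_q$ for distance in the norm $\|\cdot\|_q$.

\begin{proposition}\label{prop:contract}
There is $\zeta>0$ with the following property. Let $\TT$ be a Lagrangian twist torus of width at least $1$, and let $t\ge0$. For all $q\in\TT$ outside a set of measure $Ce^{-\zeta t}$, and all $v\in H$,
\[\dist_{g_tq}(v,V)\le e^{-\zeta t}\|v\|_q\qquad\text{and}\qquad\dist_{g_tq}(v,\RR y)\le e^{(1-\zeta)t}\|v\|_q.\]
\end{proposition}

\begin{proof}
For a function $\Phi\ge0$ of pairs, let $\Av_\rho\Phi(q)$ be its average over $\{q+v:v\in V,\ \|v\|_q\le\rho\}$. Since $y\in V$ has norm $1$,
\begin{equation}\label{eqn:plaque}
\Av_\rho\Phi\le C\Av_{\rho+r}\Big(\int_{-r}^r\Phi\circ u_s\,ds\Big)\qquad(r\le\rho\le3r).
\end{equation}
So \eqref{eqn:L2} gives $\Av_{3r}D_t^2\le C$, and Lemma \ref{lem:pointwise} then implies that $\Av_{3r}D_t\to0$ pointwise.

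Let $t'\ge t$, and cut $[-r,r]$ into intervals of length comparable to $re^{-2t}$. On each of them $D_t(u_sq)$ is constant up to a bounded factor by \eqref{eqn:const}, while $D_{t'-t}(g_tu_sq)$ has bounded average by \eqref{eqn:L2}. Hence $\int_{-r}^rD_{t'}(u_sq)\,ds\le C\int_{-r}^rD_t(u_sq)\,ds$, and \eqref{eqn:plaque} gives $\Av_rD_{t'}\le C\Av_{3r}D_t$. The right side is continuous in $(q,V)$. It follows that $\Av_rD_t\to0$ uniformly over compact subsets of $\cQ^1$.

By Cauchy--Schwarz, \eqref{eqn:drift} and \eqref{eqn:plaque},
\[\Av_r\big[(D_T\cdot\hgt\circ g_T)^{1/2}\big]\le(\Av_rD_T)^{1/2}\,(Ce^{-cT}\hgt+C)^{1/2}.\]
Given $\theta>0$, we can choose $T$ so that the right side is at most $\theta\hgt^{1/2}$ everywhere. Where $\hgt$ is large this follows from $\Av_rD_T\le C$, and elsewhere it follows from the uniform convergence.

On any twist torus, $\int\Phi\le C\int\Av_r\Phi$, by Fubini's theorem and the comparability of norms at nearby points. Set $m_j=\int(D_{jT}\cdot\hgt\circ g_{jT})^{1/2}\,d\nu_\TT$. Apply this inequality on $g_{jT}\TT$, using \eqref{eqn:const} to take $D_{jT}$ outside the average. We obtain $m_{j+1}\le C\theta m_j$, with $C$ independent of $T$. For small $\theta$, this and \eqref{eqn:tight} give $\int D_t^{1/2}\,d\nu_\TT\le Ce^{-ct}$. The proposition now follows from Markov's inequality. To pass from Hodge to AGY norms, use Lemma \ref{lem:thick}(3) at $q$ and $g_tq$, after discarding by \eqref{eqn:tight} the points where either systole is below a small power of $e^{-t}$.
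\end{proof}

\subsection{Non-concentration}
Put
\[\Bx_q(\rho,\rho')=\{q+a+ib:a,b\in H,\ \|a\|_q\le\rho,\ \|b\|_q\le\rho'\}.\]
For $\delta\le1$, the \textbf{$\delta$-tile} at $q\in\cQ$ is $\Bx_q(r\delta,r)$. It is thin in the real directions only. Let $\cN_\delta(E)$ be the least number of $\delta$-tiles whose images cover $E\subset\cQ$.

\begin{lemma}\label{lem:pack}
Let $E\subset\cQ^1$ consist of surfaces of systole at least $\epsilon$, where $\epsilon\le1/2$. Suppose that for each $q\in E$, a proportion at least $\theta$ of the $\delta$-tile at $q$ maps into $F\subset\cQ$. Then
\[\cN_\delta(E)\le\epsilon^{-C}\theta^{-1}\delta^{-d}\vol(F).\]
In particular, $\cN_1(E)\le\epsilon^{-C}$.
\end{lemma}

\begin{proof}
Choose a maximal family of tiles centered in $E$ with disjoint images. By Lemma \ref{lem:thick}(2), each image meets $F$ in volume at least $\epsilon^C\theta\delta^d$. The boxes $\Bx_q(5r\delta,5r)$ with the same centers cover $E$, and each is covered by boundedly many tiles. For the last claim, let $F$ be the set of surfaces of area at most $\epsilon^{-C}$.
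\end{proof}

\begin{proposition}\label{prop:nonconc}
For every $\sigma>0$ there is $\eta>0$ such that the following holds for all small $\delta$. If $\TT$ is a Lagrangian twist torus of width at least $\delta^{-1/\eta}$ and $E\subset\TT$ has $\nu_\TT(E)\ge\delta^\eta$, then $\cN_\delta(E)\ge\delta^{\sigma-d}$.
\end{proposition}

\begin{proof}
The statement is trivial for $\sigma=d$. It therefore suffices to deduce it for $\sigma$ from the statement for some $\sigma'<(1+\zeta)\sigma$. Take $\eta$ very small, and suppose that $E$ satisfies the hypotheses but $\cN_\delta(E)<\delta^{\sigma-d}$. Write $\lessapprox$ for an inequality that holds up to a factor $\delta^{-C\eta}$. Define $t$ and $\delta'$ by
\[\delta=e^{-(1+\zeta)t},\qquad\delta'=e^{-2t}.\]
We will find a large subset of $g_{-t}\TT$ that is covered by too few $\delta'$-tiles.

\smallskip\noindent\emph{Step 1: localization.}
By \eqref{eqn:tight} and Proposition \ref{prop:contract}, after discarding at most half of $E$ we may assume the following for all $q\in E$: both $q$ and $g_{-t}q$ have systole $\gtrapprox1$, and the conclusion of Proposition \ref{prop:contract} holds at $g_{-t}q$ for time $t$. By Lemma \ref{lem:pack}, some tile $\Bx_{q_0}(r,r)$ captures measure $\gtrapprox1$ of $E$. Work in the period chart about $q_0$. Let $\widetilde E$ be the preimage of $E$ in this tile, and let $\widetilde\nu$ be the lift of $\nu_\TT$ to $\Bx_{q_0}(10r,10r)$. Lemma \ref{lem:thick}(2) shows that $\widetilde\nu(\widetilde E)\gtrapprox1$, that $\widetilde\nu$ has mass $\lessapprox1$, and that $\widetilde E$ is covered by $\lessapprox\delta^{\sigma-d}$ tiles.

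Let $A\subset H$ be the $4\delta$-neighborhood, for $\|\cdot\|_{q_0}$, of the set of real parts of points of $\widetilde E$. Its Lebesgue measure satisfies $|A|\lessapprox\delta^\sigma$.

\smallskip\noindent\emph{Step 2: few horocycles spend much time over $A$.}
Let $\phi(x+iy)$ be the proportion of $s\in[0,r]$ with $x+sy\in A$, and let $F_\theta$ be the subset of $\Bx_{q_0}(1/4,1/4)$ where $\phi\ge\theta$. At a point of $F_\theta$, a proportion at least $\theta^2/2$ of the pairs $(s,s')$ satisfy
\[x+sy\in A,\qquad x+s'y\in A,\qquad|s-s'|\ge r\theta/4.\]
The map $(x,y)\mapsto(x+sy,x+s'y)$ has Jacobian $|s-s'|^d$. Hence
\begin{equation}\label{eqn:twopoint}
\vol(F_\theta)\le C\theta^{-d-2}|A|^2\lessapprox\theta^{-d-2}\delta^{2\sigma}.
\end{equation}

\smallskip\noindent\emph{Step 3: the set $F_\theta$ is thick around the torus.}
The measure $\widetilde\nu$ is a sum of multiples of Lebesgue measure on sheets, each of which is the full intersection of $\Bx_{q_0}(10r,10r)$ with an affine space. Consider a sheet $L$ that meets $\widetilde E$. Let $V$ be its direction and $y$ the common imaginary part of its points. Pick $q_L\in L\cap\widetilde E$ and set
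\[\Delta_L=\{v\in H:\|v\|_{g_{-t}q_L}\le re^{-t}/2\}.\]
In the norm at $q_L$, each $v\in\Delta_L$ has size at most $r/2$ by \eqref{eqn:growth}, and lies within $\delta$ of some $v_V\in V$ by Proposition \ref{prop:contract}.

Fix $a,b\in\Delta_L$ and $s\in[0,r]$. If $q=x+iy\in L$ satisfies $q+a_V+s(y+b_V)\in\widetilde E$, then $(x+a)+s(y+b)\in A$. The vector $a_V+s(y+b_V)$ lies in $V$ and has $\|\cdot\|_{q_0}$-norm at most $8r$. By translation invariance, such $q$ have measure $\widetilde\nu(L\cap\widetilde E)$. Averaging over $s$ gives
\[\int_L\phi(q+a+ib)\,d\widetilde\nu(q)\ge\widetilde\nu(L\cap\widetilde E).\]
Now average over $a$ and $b$, and sum over the sheets. We find $\theta\gtrapprox1$ and a set of points $q$ of measure $\gtrapprox1$ such that $\phi$ has average at least $2\theta$ on $q+\Delta_L+i\Delta_L$, where $L$ is the sheet of $q$. For these $q$, a proportion at least $\theta$ of $q+\Delta_L+i\Delta_L$ lies in $F_\theta$.

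\smallskip\noindent\emph{Step 4: flowing back.}
Let $E'\subset g_{-t}\TT$ be the image of this set of points under $g_{-t}$. It has measure $\gtrapprox1$. For $q\in L$, \eqref{eqn:growth} places $g_{-t}q$ within $22r$ of $g_{-t}q_L$, so the norms and systoles at these two points agree up to a factor $2$. Therefore
\[g_{-t}(q+\Delta_L+i\Delta_L)=g_{-t}q+e^{-t}\Delta_L+ie^t\Delta_L\]
lies in the $\delta'$-tile at $g_{-t}q$ and fills a definite proportion of it. Since $g_{-t}$ preserves volume, Lemma \ref{lem:pack} and \eqref{eqn:twopoint} give
\[\cN_{\delta'}(E')\lessapprox\delta^{2\sigma}(\delta')^{-d}=(\delta')^{(1+\zeta)\sigma-d}.\]
The width of $g_{-t}\TT$ is at least $\delta^{1-1/\eta}$. For small enough $\eta$, this contradicts the statement for $\sigma'$.
\end{proof}

\subsection{Equidistribution}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Subtract from $f$ its $\nu_\cQ$-mean, and extend it to $\cQ$ by scale invariance. For large $R$, put $f_R=\frac1R\int_0^Rf\circ u_s\,ds$. This function is $CR^2$-Lipschitz and has the same $\nu_\TT$-integral as $f$. Since the geodesic flow normalizes the horocycle flow, we also have $|f_R\circ g_\rho-f_R|\le C|\rho|$. Define $t$ and $\delta$ by
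\[e^{-\zeta t}=R^{-3},\qquad\delta=e^{-2t}R^{-3}.\]
By Theorem \ref{thm:inputs}(3), $\int f_R^2\,d\nu_\cQ\le C\delta^{2\sigma}$ for a fixed $\sigma>0$. Let $\eta$ be given by Proposition \ref{prop:nonconc}. Take $R$ to be a small enough power of $w(\TT)$ that $g_{-t}\TT$ has width at least $\delta^{-1/\eta}$, and let $\theta$ be a very small power of $\delta$.

Suppose that $|\int f\,d\nu_\TT|\ge4\theta$. Then $|f_R|\ge2\theta$ on a set of measure at least $\theta$. So there is $E\subset g_{-t}\TT$, of measure at least $\theta/2$, on which $|f_R\circ g_t|\ge2\theta$, the systole is at least $\theta^C$, and the conclusion of Proposition \ref{prop:contract} holds.

Let $q'\in E$, write $q=g_tq'=x+iy$, and consider $q'+a+ib\in\Bx_{q'}(r\delta,\theta^2)$. By \eqref{eqn:growth} and the second inequality of Proposition \ref{prop:contract},
\[g_t(q'+a+ib)=q+i\rho y+O(R^{-3}),\qquad|\rho|\le2\theta^2,\]
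in the norm at $q$. The surface $q+i\rho y$ is a multiple of $g_{\rho'}q$ with $\rho'=O(\theta^2)$. Thus $|f_R\circ g_t|\ge\theta$ throughout $\Bx_{q'}(r\delta,\theta^2)$, which is a proportion at least $\theta^{2d}$ of the $\delta$-tile at $q'$.

By Chebyshev's inequality, the surfaces of area at most $\theta^{-C}$ with $|f_R\circ g_t|\ge\theta$ have volume at most $\theta^{-C}\delta^{2\sigma}$. Lemma \ref{lem:pack} now gives $\cN_\delta(E)\le\theta^{-C}\delta^{2\sigma-d}$, contradicting Proposition \ref{prop:nonconc}. Hence $|\int f\,d\nu_\TT|<4\theta$ once the width is large.
\end{proof}

\section{Hyperbolic twist tori}\label{sec:hyp}

We now transfer Theorem \ref{thm:flat} to $\PoM$. Multiplicative constants may depend on $\bfb$, but exponents of power laws depend only on $(g,n)$.

\subsection{Ribbon graphs}\label{subsec:ribbon}
Let $P$ be a component of $S\setminus\gamma$ with boundary lengths $a\le b\le c$, holes again counting as $0$. We associate to $P$ a metric ribbon graph with these boundary lengths. If $c<a+b$, it is the theta graph with edges of lengths $(a+b-c)/2$, $(a+c-b)/2$ and $(b+c-a)/2$. Otherwise it consists of two \textbf{loops}, of lengths $a$ and $b$, joined by a \textbf{bar} of length $(c-a-b)/2$. Edges of length zero are collapsed, and a collapsed loop leaves a vertex marked by the corresponding hole.

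Joining these graphs by cylinders of circumferences $\ell_j$ and heights $h_j$ gives a flat twist torus $\TT_\gamma(\bfl,\bfh)$ of width $w_\gamma(\bfl)$. Let $\cQ$ be the stratum component containing it. A pair of pants of excess zero contributes one point of $\Sigma$, which is a double zero or, if $P$ has a hole, a marked regular point. Every other pair of pants contributes two points, which are simple poles at holes and simple zeros otherwise. When $\nabla_\gamma(\bfl)=0$ we obtain the principal stratum, which is connected.

\begin{lemma}\label{lem:lagr}
The torus $\TT_\gamma(\bfl,\bfh)$ is Lagrangian. If $\nabla_\gamma(\bfl)>0$, then $d\le2N-1$.
\end{lemma}

\begin{proof}
Write $\nabla=\nabla_\gamma(\bfl)$. There are $2(2g-2+n)-\nabla$ points in $\Sigma$, of which $\nabla$ have even order. The standard dimension formulas show that the kernel of $H\to\overline H$ has dimension $k$ and that $d=2N-k$, where $k=\nabla-1$ for squares of abelian differentials and $k=\nabla$ otherwise. In the first case $\nabla=2g-2+n\ge2$, so the second claim follows. The space $\overline V$ is isotropic, so $\dim\overline V\le N-k$. Since $\dim V=N$, equality holds and $V$ contains the kernel.
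\end{proof}

A hyperbolic pair of pants has a reflection fixing its three seams. The ribbon graph has a corresponding reflection, which fixes the midpoints of the edges of a theta graph, or else the bar and the midpoints of the loops. On each boundary circle coming from $\gamma$, both reflections have two antipodal fixed points. Identify the flat and hyperbolic circles by the orientation preserving isometry that matches corresponding fixed points.

Given $q\in\TT_\gamma(\bfl,\bfh)$, vertical projection across each cylinder now tells us how to glue the hyperbolic pairs of pants. Call the result $X_q$, and put $\lambda_q=\bfh\gamma$. The map $q\mapsto(X_q,\lambda_q)$ respects markings and twisting. It therefore takes the Lebesgue measure of the flat torus to $\mu_\gamma(\bfl,\bfh)$. From now on, all flat tori are of this form.

\subsection{Hyperbolic lengths from flat data}
Identify $T^1\mathbb H^2$ with $\PSL_2\RR$ so that right multiplication by
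\[A(x)=\begin{pmatrix}e^{x/2}&0\\0&e^{-x/2}\end{pmatrix}\qquad\text{and}\qquad G(m)=\begin{pmatrix}\cosh\frac m2&\sinh\frac m2\\ \sinh\frac m2&\cosh\frac m2\end{pmatrix}\]
transports a vector forward by $x$ and to its left by $m$, respectively. A point in a cylinder of $q$, together with a horizontal direction, projects vertically to a unit vector tangent to $\gamma$ in $X_q$. Following this vector along a loop computes the holonomy of $X_q$. Inside a cylinder, a horizontal displacement $x$ contributes $A(x)$. Reversing the horizontal direction contributes $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

To describe the crossing of an edge, define for $z\in\Sigma$
\[\chi(z)=1,\quad\sqrt2,\quad2\cosh(\beta/2),\quad2\cosh(\beta/4)\]
according as $z$ has order $1$, $2$, $-1$ or $0$. In the last two cases $\beta$ is the length of the hole at $z$.

\begin{lemma}\label{lem:cross}
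Suppose the width is $w\ge1$. Crossing an edge upward, at distances $x_-$ and $x_+$ from its left and right endpoints $z_-$ and $z_+$, contributes
\[K=\begin{pmatrix}\sqrt{1+k_-k_+}&k_-\\k_+&\sqrt{1+k_-k_+}\end{pmatrix},\qquad k_\pm=\big(\chi(z_\pm)+O(e^{-w/2})\big)e^{-x_\pm}.\]
\end{lemma}

\begin{proof}
Let $I$ be the edge, and let $m$ be the length of the orthogeodesic dual to it. By the reflection symmetry, both feet of this orthogeodesic correspond to the same position along $I$, say at signed distances $\xi_\pm$ from $z_\pm$. So $K=A(\xi_--x_-)G(m)A(x_--\xi_-)$. This has the stated shape, with $k_\pm=\chi_\pm e^{-x_\pm}$ and $\chi_\pm=e^{\xi_\pm}\sinh(m/2)$. It remains to estimate $\chi_\pm$. In the rest of the proof, $a,b,c$ are the true boundary lengths of the pair of pants, in a convenient order.

If $I$ is not a bar, the orthogeodesic is a seam between curves of $\gamma$ of lengths $a\le b$, and $\xi_\pm=|I|/2$. The hexagon formula gives
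\[\chi_\pm^2=e^{|I|}\,\frac{\cosh\frac c2+\cosh\frac{b-a}2}{2\sinh\frac a2\sinh\frac b2}
=\big(1+O(e^{-w})\big)\,e^{|I|-\frac{a+b}2}\Big(2\cosh\frac c2+2\cosh\frac{b-a}2\Big).\]
For a theta graph $|I|=(a+b-c)/2$, and for a loop $|I|=a$. Up to $O(e^{-w})$, the right side is $1$ unless the excess is zero. If the excess is zero, then either $c=b-a$ and we get $2$, or $a=b$ and $c=\beta$ and we get $4\cosh^2(\beta/4)$.

If $I$ is a bar, the orthogeodesic joins a boundary of length $c$ to itself and separates the other two. Its feet lie at distances $t_a$ and $t_b$ from the seams leading to those boundaries. The pentagon formula gives
\begin{equation}\label{eqn:pentagon}
\sinh\tfrac m2\,\sinh t_a=\cosh\tfrac a2,\qquad\sinh\tfrac m2\,\sinh t_b=\cosh\tfrac b2,\qquad t_a+t_b=\tfrac c2.
\end{equation}
Say $z_-$ lies on the side of $a$. Then $\xi_-=t_a-a'/2$, where $a'=0$ for a hole and $a'=a$ otherwise. Thus
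\[\chi_-=2\cosh(a/2)\,e^{-a'/2}/(1-e^{-2t_a}),\]
and similarly for $\chi_+$. One of $\xi_\pm$ is at least $w/2$, so $\sinh(m/2)\le Ce^{-w/2}$. By \eqref{eqn:pentagon}, both $t_a$ and $t_b$ are then at least $w/2-C$, and the estimate follows.
\end{proof}

A \textbf{prong} is a horizontal separatrix leaving a point of $\Sigma$. Call a loop on $q$ \textbf{monotone} if it is piecewise straight, is transverse to the horizontal foliation away from $\Sigma$, and is pushed off each visit to $\Sigma$ across one or two prongs. It has \textbf{size} at most $\Lambda$ if its length and its number of segments are at most $\Lambda$. A monotone loop $\alpha$ is a closed transversal after the push-offs, so its vertical variation is $i(\lambda_q,\alpha)$.

An essential, nonperipheral simple closed curve has a flat geodesic representative made of saddle connections, which may run through the holes; see \cite[\S2]{DLR}. If it is shorter than the width, it is monotone. Indeed, none of its segments is horizontal, and each of its angles is at least $\pi$ and so contains a prong. At a zero we push to a side with at most two prongs. At a hole, simplicity bounds the angle by the cone angle, which is at most $2\pi$.

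Along a monotone loop, choose the horizontal direction so that the loop always moves upward. By Lemma \ref{lem:cross}, a visit to $z$ contributes, up to an error $O(e^{-w/2})$, one of
\begin{equation}\label{eqn:vertex}
U=\begin{pmatrix}1&\chi(z)\\0&1\end{pmatrix},\qquad-UJU=\begin{pmatrix}\chi(z)&\chi(z)^2-1\\1&\chi(z)\end{pmatrix},
\end{equation}
or one of their transposes. All of these have nonnegative entries.

A \textbf{mark} of $\alpha$ is an intersection with a prong away from $\Sigma$. Its \textbf{depth} is the distance along the prong. So each crossing of an edge carries two marks, of depths $x_\pm$. Suppose $\alpha$ has size at most $\Lambda$ and $\sys(q)\ge\epsilon$, where $\epsilon\le1/2$. Two straight segments of length at most $\epsilon/10$ cross a bounded number of times. Hence
\begin{equation}\label{eqn:marks}
\#\{\text{marks of depth in }[j,j+1]\}\le C\Lambda\epsilon^{-2}\qquad\text{for every }j\ge0.
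\end{equation}
By Lemma \ref{lem:cross}, the sum of $\|K-\mathrm{Id}\|$ over all crossings is at most $C\Lambda\epsilon^{-2}$. So every subproduct of the holonomy has norm at most $\exp(C\Lambda\epsilon^{-2})$, and in particular
\begin{equation}\label{eqn:upper}
\ell_{X_q}(\alpha)\le C\Lambda\epsilon^{-2}.
\end{equation}

Suppose now that $w>6R$, where $R\ge1$. Let $\cS$ be a set of marks of depth at most $3R$ that contains all those of depth at most $R$. Each crossing carries at most one mark of $\cS$. If it carries one, of depth $x$ on a prong from $z$, replace $K$ by the unipotent matrix whose corresponding off-diagonal entry is $\chi(z)e^{-x}$. Replace every other $K$ by the identity, and use the matrices \eqref{eqn:vertex} at visits to $\Sigma$. Let $\operatorname{tr}_\cS$ be the trace of the resulting product. By \eqref{eqn:marks}, the changes have total norm at most $C\Lambda\epsilon^{-2}e^{-R}$. Therefore
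\begin{equation}\label{eqn:trace}
\big|2\cosh(\ell_{X_q}(\alpha)/2)-\operatorname{tr}_\cS\big|\le\exp(C\Lambda\epsilon^{-2}-R).
\end{equation}

Let $R=\epsilon^{-C_1}$, where $C_1=C_1(g,n)$ is large. Call a point of a torus of width at least $R^2$ \textbf{good} if its systole is at least $\epsilon$ and it has no saddle connection $I$ with $|x(I)|\le10R$ and $|y(I)|\le R^{-2}$.

\begin{proposition}\label{prop:transfer}
Let $f$ be a compactly supported Lipschitz function on $\PoM$, and let $\epsilon$ be sufficiently small.
\begin{enumerate}
\item In a torus of width at least $R^2$, the good points have measure at least $1-C\epsilon^c$. Their images lie in a compact subset of $\PoM$ depending only on $\epsilon$.
\item If $q,q'\in\cQ^1$ are good points of any two such tori and $\dAGY(q,q')\le R^{-8}$, then
\[|f(X_q,\lambda_q)-f(X_{q'},\lambda_{q'})|\le C_f/R.\]
\end{enumerate}
\end{proposition}

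\begin{proof}
If $e^t=R^{3/2}$, then $g_{-t}$ shrinks a forbidden saddle connection to length $O(R^{-1/2})$. So the measure bound follows from \eqref{eqn:tight}. There are finitely many combinatorial types of Delaunay triangulation. For each, fix a filling system $\mathcal F$ of simple closed curves on $S$. On a good surface these curves have flat length at most $\epsilon^{-C}$, and hence $\ell_{X_q}(\mathcal F)\le\epsilon^{-C}$ by \eqref{eqn:upper}. This confines $X_q$ to a compact set and proves (1).

For (2), fix a finite set $\mathcal A$ of simple closed curves whose lengths and intersection numbers give a proper, locally bi-Lipschitz embedding of $\T\times\ML$ in Euclidean space. By symmetry we may assume that $(X_q,\lambda_q)$ lies in the support of $f$. Choose a marking that places it in a fixed compact subset of $\T\times\ML$. It suffices to compare the length and the intersection number of each $\alpha\in\mathcal A$ at the two points.

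By the collar lemma, $i(\alpha,\mathcal F)\le C_f\,\ell_{X_q}(\mathcal F)$. Since $\mathcal F$ fills, $\alpha$ is homotopic to a path that follows $O(i(\alpha,\mathcal F))$ Delaunay edges. So its flat geodesic representative, which we also call $\alpha$, is monotone of size at most $\epsilon^{-C}$. By Lemma \ref{lem:thick}(1), there is a piecewise affine map $\Psi:q\to q'$ with derivative within $R^{-7}$ of the identity. We use it to mark $q'$. Since $q$ is good, the segments of $\alpha$ have slope at least $R^{-3}$ in absolute value. So $\Psi(\alpha)$ is also monotone of size at most $\epsilon^{-C}$, and it crosses the same prongs at its visits to $\Sigma$. We choose $C_1$ so that $\Lambda\epsilon^{-2}\le R^{1/2}$ for both loops.

On either loop, the marks of depth at most $4R$ are separated by vertical distance at least $R^{-2}$ from each other and from the visits to $\Sigma$. Otherwise, the prongs and the intervening piece of the loop would form an essential path between points of $\Sigma$, with horizontal variation at most $9R$ and vertical variation at most $R^{-2}$. Tightening it would produce a forbidden saddle connection.

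The preimage under $\Psi$ of a prong of $q'$ has slope $O(R^{-7})$. Goodness keeps other points of $\Sigma$ out of the way, so up to depth $4R$ it stays within vertical distance $O(R^{-6})$ of the corresponding prong of $q$. Let $\cS$ be the set of marks of $\alpha$ of depth at most $2R$. By the separation just established, $\cS$ corresponds to a set $\cS'$ of marks of $\Psi(\alpha)$ that contains all those of depth at most $R$. Corresponding marks occur in the same order and come from the same points of $\Sigma$ on the same side. Each mark moves along the loop by $O(R^{-6})$ vertically, and so by $O(R^{-3})$ horizontally.

Thus $\operatorname{tr}_\cS$ and $\operatorname{tr}_{\cS'}$ are traces of products of at most $R^2$ nonnegative matrices, after merging consecutive diagonal factors, and corresponding entries agree up to a factor $1+O(R^{-3})$. There is no cancellation, so the traces agree up to a factor $1+O(1/R)$. Since $\ell_{X_q}(\alpha)$ lies in a compact subset of $(0,\infty)$, \eqref{eqn:trace} gives $|\ell_{X_q}(\alpha)-\ell_{X_{q'}}(\alpha)|\le C_f/R$. The vertical variations of the two loops differ by $O(R^{-6})$, and hence so do the intersection numbers.
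\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Consider two tori in $\cQ^1$ of width at least $w$, with hyperbolic measures $\mu$ and $\mu'$. By Theorem \ref{thm:flat} and Kantorovich--Rubinstein duality, their Lebesgue measures have a coupling for which the mean of $\min(\dAGY,1)$ is at most $Cw^{-c}$. Let $\epsilon$ be a small enough power of $1/w$. Then, outside a set whose measure is bounded by a power of $1/w$, the coupled points are good and at distance at most $R^{-8}$. Proposition \ref{prop:transfer} gives
\begin{equation}\label{eqn:cauchy}
\left|\int f\,d\mu-\int f\,d\mu'\right|\le C_fw^{-\kappa}.
\end{equation}
So the measures converge, as the width tends to infinity, to a limit $\mu_\cQ$ depending only on $\cQ$. It is earthquake flow invariant, and it is a probability measure by Proposition \ref{prop:transfer}(1). Letting $\mu'\to\mu_\cQ$ in \eqref{eqn:cauchy} proves the estimate. Only finitely many components $\cQ$ occur, so the constants are uniform.

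Now let $\cQ$ be the principal stratum. Put $|\bfl|=\sum\ell_j$ and $\bfh_{\bfl}=(1,\dots,1)/|\bfl|$. Wolpert's formula $d\vol_{\WP}=\prod d\ell_j\,d\tau_j$ and unfolding give a constant $c_\gamma>0$ such that
\[\int_{|\bfl|\le L}\Big(\int f\,d\mu_\gamma(\bfl,\bfh_{\bfl})\Big)\prod_j\ell_j\,d\ell_j
=c_\gamma\int_\M\sum_{\substack{\alpha\in\Mod(S)\cdot\gamma\\ \ell_X(\alpha)\le L}}f\Big(X,\frac\alpha{\ell_X(\alpha)}\Big)\,d\vol_{\WP}(X).\]
Divide by $L^{2N}$ and let $L\to\infty$. Almost every $\bfl$ has $\nabla_\gamma(\bfl)=0$, and the width is homogeneous in $\bfl$. So the left side tends to a fixed positive multiple of $\int f\,d\mu_\cQ$. By Mirzakhani's theorem \cite[Theorem 6.4]{MirzGrowth}, the measures $L^{-2N}\sum_\alpha\delta_{\alpha/L}$ on $\ML$ converge to a multiple of Thurston measure. By bounded convergence over the support of $f$, the right side tends to a fixed multiple of $\int f\,d\mu_{\Mirz}$. Since $\mu_\cQ$ is a probability measure, it equals $\mu_{\Mirz}/b_S$. This proves (1).

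Item (2) is a special case of the last assertion of Theorem \ref{thm:criterion}, which we prove next by an independent argument.
\end{proof}

\section{Other limits}\label{sec:other}

\subsection{Bounded lengths and excesses}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If all lengths and excesses diverge, convergence follows from Theorem \ref{mainthm}(1). The converse follows from the last assertion by passing to a subsequence. To prove that assertion, we may assume that either some $\ell_j$ is bounded, or all lengths diverge and some $\ex(P)$ is bounded.

For $\mu_{\Mirz}$-almost every $(X,\lambda)$, the lamination $\lambda$ has no closed leaf and its complementary regions are ideal triangles and monogons with one hole. We show that no such pair lies in the support of a limit measure. If it did, it would be a limit of marked points of the tori. A Hausdorff limit of the corresponding pants decompositions contains $\lambda$ and avoids a neighborhood of the holes. No leaf avoiding such a neighborhood can be added to $\lambda$, so this limit equals $\lambda$. If some $\ell_j$ were bounded, the limit would have a closed leaf, which is impossible.

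In the remaining case, let $a,b,c$ be the true boundary lengths of $P$, with $c$ the longest. Then $c\to\infty$ and $c-a-b$ is bounded. Let $m$ be the length of the simple orthogeodesic in $P$ from the longest boundary to itself. The equations \eqref{eqn:pentagon} hold in every pair of pants, and eliminating $t_a,t_b$ gives
\[\sinh^2\tfrac m2\,\sinh^2\tfrac c2=\cosh^2\tfrac a2+\cosh^2\tfrac b2+2\cosh\tfrac a2\cosh\tfrac b2\cosh\tfrac c2.\]
So $m$ stays in a compact subset of $(0,\infty)$. In the limit we obtain an arc of positive length in a complementary region of $\lambda$, orthogonal to $\lambda$ at both ends and without transverse self-intersections. An ideal triangle has no such arc, because any two of its sides are asymptotic. In the universal cover of a monogon with a hole, consecutive sides are asymptotic, and an arc joining nonconsecutive sides crosses its translate. This is a contradiction.
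\end{proof}

\subsection{Telling the limits apart on moduli space}
We compare the mass of the deepest part of the thin part. Let $\M^\varepsilon\subset\M$ be the closed set of surfaces having a pants decomposition all of whose curves have length at most $\varepsilon$.

\begin{proof}[Proof of Theorem \ref{thm:cusps}]
For small $\varepsilon$, Mirzakhani's bound \cite[Proposition 3.6]{MirzGrowth} says that $B(X)\le C\prod_j\ell_X(\alpha_j)^{-1}$ on $\M^\varepsilon$, where the $\alpha_j$ are the short curves. Integrating in Fenchel--Nielsen coordinates gives
\begin{equation}\label{eqn:Mirzthin}
p_*\mu_{\Mirz}(\M^\varepsilon)\le C\varepsilon^N.
\end{equation}
Suppose $\nabla_\gamma(\bfl)>0$. We show that $p_*\mu_\cQ$ violates this bound.

Rotate a point of $\TT_\gamma(\bfl,\bfh)$ so that its $N$ cylinders are vertical. Take a small open neighborhood in $\cQ$ on which these cylinders persist and their moduli vary by less than $1$. For large $M$, choose integers $m_1,\dots,m_N\in[M,2M]$ and lengthen the $j$th cylinder so as to add $m_j$ to its modulus. In period coordinates this adds to each cross curve a fixed multiple of the period of its core curve, so it preserves volume. Different choices of the $m_j$ give disjoint sets of surfaces with labeled cylinders. Forgetting the labels is boundedly many-to-one, because cylinders of modulus greater than $1$ cannot cross.

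We obtain an open set of volume at least $cM^N$, consisting of surfaces of area comparable to $M$ and systole at least $c$. Rescale these surfaces to unit area and apply $g_{-t}$, where $e^t=M^{1/2-\theta}$ and $\theta=1/(2N)$. Call the resulting open set $\Omega\subset\cQ^1$. By Lemma \ref{lem:lagr},
\[\nu_\cQ(\Omega)\ge cM^{N-d}\ge cM^{1-N}.\]
Each $q\in\Omega$ has systole at least $c/M$. It contains $N$ disjoint cylinders of area at least $c$, whose middle curves $\alpha_j$ form a pants decomposition and satisfy
\[|x(\alpha_j)|\le CM^{\theta-1},\qquad|y(\alpha_j)|\le CM^{-\theta}.\]
A horizontal segment from $\alpha_j$ to the boundary of its cylinder therefore has length at least $cM^\theta$.

Now suppose that $q\in\Omega$ lies on a torus of width at least $1$. Every mark of $\alpha_j$ has depth at least $cM^\theta$. By Lemma \ref{lem:cross} and \eqref{eqn:marks}, the sum of $\|K-\mathrm{Id}\|$ along $\alpha_j$ is at most $CM^2\exp(-cM^\theta)$. Hence
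\[2\cosh(\ell_{X_q}(\alpha_j)/2)=2\cosh(x(\alpha_j)/2)+O\big(M^2\exp(-cM^\theta)\big),\]
and $X_q\in\M^\varepsilon$ with $\varepsilon=CM^{\theta-1}$. Let the width tend to infinity. Since $\Omega$ is open and $\M^\varepsilon$ is closed, Theorems \ref{mainthm} and \ref{thm:flat} give
\[p_*\mu_\cQ(\M^\varepsilon)\ge\nu_\cQ(\Omega)\ge cM^{1-N}.\]
On the other hand, \eqref{eqn:Mirzthin} bounds $p_*\mu_{\Mirz}(\M^\varepsilon)$ by $CM^{1/2-N}$. Taking $M$ large shows that $p_*\mu_\cQ\ne p_*\mu_{\Mirz}/b_S$.

Finally, let $\bfl=(L,\dots,L)$. A pair of pants has excess $0$ if it has exactly one cusp, and excess $L/2$ otherwise. By Theorem \ref{mainthm}, $\tau_\gamma(\bfl)$ converges to $p_*\mu_\cQ$ as $L\to\infty$. This is the measure in Question \ref{q:main} exactly when no pair of pants has one cusp. Each pair of pants has at most two cusps, so for odd $n$ at least one has exactly one.
\end{proof}

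\end{document}
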